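\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]

\newcommand{\mR}{\mathbb{R}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\mH}{\mathbb{H}}
\newcommand{\mA}{\mathbb{A}}
\newcommand{\mT}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\Eul}{\mathrm{Eul}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title[Gauss--Bonnet integrals on monopole spaces]
{The Gauss--Bonnet--Chern integral on monopole moduli spaces for all simple gauge groups}
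\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Euler form is integrated over the centred moduli space of monopoles on $\mR^3$, for every compact simple gauge group, every regular mass and every magnetic charge $\gamma$. The integral converges absolutely and equals the Euler characteristic, with no contribution from infinity. It vanishes unless $\gamma=k\alpha^\vee$ is a multiple of a coroot, and then it equals $k$ times the Dynkin index of the corresponding subgroup $SU(2)$. This establishes for all gauge groups the equality that Dorey, Khoze and Mattis conjectured for $SU(2)$. The proof uses no asymptotic expansion of the metric. It rests on bounds for the curvature and the volume which hold uniformly over all patterns of clustering.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Magnetic monopoles are the solitons of four-dimensional gauge theories and the instantons of three-dimensional ones. Their moduli spaces are non-compact hyperk\"ahler manifolds. In the maximally supersymmetric theory, the Berezin integral over the fermionic zero modes produces the Euler form of the moduli space. The integral of this form is the coefficient of an instanton contribution, and it is also the bulk term of the index that counts bound states of monopoles \cite{DKM, DHK}.

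On a non-compact manifold such an integral may diverge, or may differ from the Euler characteristic by a term at infinity. For gauge group $SU(2)$ and charge $k$, Dorey, Khoze and Mattis \cite{DKM} conjectured that there is no such term, so that the integral equals $k$ by \cite{SS}. They identified the obstacle: the regions at infinity where some monopoles stay close together while others separate. For a group of higher rank there are several species of monopoles and several mass parameters. Moreover, clusters carry internal charges which interact at long range.

In this paper we solve the problem for every compact simple group with maximal symmetry breaking. Let $M^0$ be the centred moduli space of charge $\gamma$ (Definition \ref{centred}), and let the short coroots have squared length $2$. Our main result, Theorem \ref{main}, is
\begin{equation}\label{result}
\int_{M^0}\Eul=\chi(M^0)=
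\begin{cases}
k\,|\alpha^\vee|^2/2&\text{if $\gamma=k\alpha^\vee$ for a positive root $\alpha$},\\
0&\text{otherwise}.
\end{cases}
\end{equation}
In particular, the integral is independent of the masses. The same estimates show that all Chern--Weil and Rozansky--Witten integrals \cite{RW} of these spaces converge absolutely (Corollary \ref{conv}). For the problem of defining such integrals on non-compact manifolds, see \cite{HT, RS}.

Earlier evaluations rely on an explicit metric. For two $SU(2)$ monopoles, Gauntlett and Harvey obtained the value $2$ from the Atiyah--Hitchin metric, as recounted in \cite{DKM}. In higher rank the metric is explicit when each species occurs at most once \cite{LWY}. For $SU(2)$, the asymptotics of the metric were studied in \cite{Bi1, Bi2, KS}, and a full compactification was announced in \cite{FKS}.

We use none of these descriptions, and work directly with the fields on $\mR^3$. The concentration of a monopole near boundedly many points is due to Taubes \cite{T2}, and our decay estimates use the methods of \cite{JT}. We prove the uniform versions that we need. The curvature formula is the monopole form of the one in \cite{GP}. Removing a boundary term by a suitable exhaustion is a classical idea \cite{CG}, although here the volume is infinite.

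The paper is organized as follows. Section \ref{prelim} recalls the moduli spaces, and Section \ref{outline} outlines the argument. Section \ref{uniform} contains estimates for the monopole fields. These lead to bounds for the curvature in Section \ref{curv}, and to an exhaustion and a volume bound in Section \ref{infinity}. The integral is evaluated in Section \ref{integral}, which is followed by a short conclusion.

\section{Preliminaries}\label{prelim}

Let $G$ be compact, simple and simply connected, with maximal torus $T$ and Lie algebras $\ft\subset\fg$. Roots $\alpha$ are real linear forms on $\ft$, and the coroots satisfy $\alpha(\alpha^\vee)=2$ and $\exp(2\pi\alpha^\vee)=1$. The invariant inner product is normalized so that the short coroots have squared length $2$. Fix a regular element $\mu\in\ft$, the mass, and call $\alpha$ positive if $\alpha(\mu)>0$. Fix also a charge $\gamma=\sum n_i\alpha_i^\vee\ne0$, where the $\alpha_i$ are the simple roots and $n_i\in\mZ_{\ge0}$.

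The constants implicit in $\lesssim$ and $O(\cdot)$ depend only on $G$, $\mu$ and $\gamma$. They never depend on the individual monopole. Pointwise inner products are written $\langle\cdot,\cdot\rangle$, and $L^2$ products $(\cdot,\cdot)$.

\subsection{Monopoles}

A monopole is a pair $\mA=(A,\Phi)$, consisting of a $G$-connection and an adjoint Higgs field on $\mR^3$, with $F_A=-*\nabla\Phi$. The sign is a choice of orientation. At infinity it is required to approach the abelian Dirac solution with Higgs field $\mu-\gamma/(2|x|)$.

Let $i_0=1,i_1,i_2,i_3$ be the quaternion units, and put $\nabla_0=[\Phi,\cdot]$. A variation of $\mA$ is written $a=\sum a_\nu i_\nu$, with values in $\fg\otimes\mH$, where $a_0$ is the variation of $\Phi$. Greek indices run from $0$ to $3$, and $j$ runs from $1$ to $3$. The symbol $\nabla a$ includes $\nabla_0a$. Define
\[
D=-\sum\bar i_\nu\nabla_\nu,\qquad D^*=\sum i_\nu\nabla_\nu,\qquad \Delta=-\sum\nabla_\nu^2,
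\]
\[
Q(a,b)=\sum\bar i_\kappa i_\nu[a_\kappa,b_\nu],\qquad t=D^*\Phi,\qquad e=|t|^2.
\]
The form $\im Q$ is symmetric and $\re Q$ is antisymmetric. For a monopole $\mA$, direct calculation gives
\begin{equation}\label{weitz}
DD^*=\Delta,\qquad D^*Da=\Delta a+2Q(t,a),\qquad Dt=\Delta\Phi=0.
\end{equation}
The pair $\mA+a$ is a monopole exactly when $\im Da=\frac12Q(a,a)$. We also have $|\Phi|\le|\mu|$ and $\int e=2\pi\langle\mu,\gamma\rangle$.

On ordinary functions we use $\partial=\sum i_j\partial_j$, $D_0=-\sum\bar i_j\partial_j$ and $\Delta_0=D_0\partial=-\sum\partial_j^2$. Let $\Gamma=1/(4\pi|x|)$. By the Kato and Sobolev inequalities, $\Delta$ has an inverse on $L^{6/5}$, and
\begin{equation}\label{green}
|\Delta^{-1}q|\le\Gamma*|q|,\qquad \|D^*\Delta^{-1}q\|_2^2=(q,\Delta^{-1}q)\lesssim\|q\|_{6/5}^2.
\end{equation}
An $L^2$ solution of $Da=0$ is called a \emph{zero mode}. The orthogonal projection onto the zero modes is $\Pi=1-D^*\Delta^{-1}D$.

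\subsection{The moduli space}

Let $H^1$ be the space of fields $a$ with $a,\nabla a\in L^2$. Let $\cC$ consist of the pairs which differ by an element of $H^1$ from a fixed smooth pair, equal to the Dirac solution near infinity. The framed moduli space $M$ is the set of monopoles in $\cC$, modulo the gauge transformations $g$ with $\nabla g\in H^1$ and $g-1\in L^6$. We use the following foundational facts. See \cite{T1, AH}, and \cite{Me} for a construction for arbitrary $G$.

\begin{itemize}
\item $M$ is a hyperk\"ahler manifold of dimension $4\sum n_i$. Its tangent space is the space of zero modes, with the $L^2$ metric and the right action of $\mH$. The small solutions of $Da=\frac12Q(a,a)$ form a chart.
\item Each point has a smooth representative, and the conjugacy class of $\Phi(x)$ tends to that of $\mu$ as $x\to\infty$.
\item The torus $T$ acts isometrically by changing the framing, and its orbits are the isomorphism classes of monopoles. The translations act freely, properly and isometrically. The rotations about the third axis also act isometrically, and commute with $T$.
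\end{itemize}

Up to sign, $t$ generates the phase flow $\exp(s\mu)\in T$, and the $ti_j$ generate the translations. The one-form $(t,a)=-\int\langle F_A\wedge a\rangle$ is the differential of a Chern--Simons functional on $\cC$. With our normalization, a gauge transformation changes that functional by an element of $4\pi^2\mZ$. Hence there is a total phase
\[
\varphi:M\to\mR/2\pi\mZ,\qquad d\varphi=\frac1{2\pi}(t,\cdot).
\]
The Killing field $t$ has closed dual form, so it is parallel. The same then holds for the $ti_j$.

\begin{definition}\label{centred}
Put $N=M/\mR^3$. The centred moduli space is $M^0=\varphi^{-1}(0)\subset N$.
\end{definition}

Thus $M^0$ is hyperk\"ahler with tangent space $(t\mH)^\perp$, and $M$ is locally the product $\mR^4\times M^0$. The phase flow maps all level sets of $\varphi$ isometrically onto one another. We do not require $M^0$ to be connected. Its Euler form, the Pfaffian of $R/2\pi$, is denoted by $\Eul$.

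The set of monopoles in the flat space $\cC$ has second fundamental form $D^*\Delta^{-1}\im Q(a,b)$. The vertical part of the bracket of two horizontal fields is $\pm2D^*\Delta^{-1}\re Q(a,b)$. As in \cite{GP}, the equations of Gauss and O'Neill therefore give
\begin{align*}
R(a,b,b,a)={}&(Q(a,a),\Delta^{-1}Q(b,b))-(\im Q(a,b),\Delta^{-1}\im Q(a,b))\\
&+3(\re Q(a,b),\Delta^{-1}\re Q(a,b)).
\end{align*}
Polarizing in $a$, we obtain
\begin{equation}\label{R}
R(v,b,b,c)=(Q(v,c),\Delta^{-1}q_1)+(Q(v,b),\Delta^{-1}q_2),
\end{equation}
where
\[
q_1=Q(b,b),\qquad q_2=3\re Q(c,b)-\im Q(c,b).
\]
By the first Bianchi identity, these values determine $R(v,\cdot,\cdot,\cdot)$.

\begin{lemma}\label{algebra}
The identity $\langle c,q_1\rangle+\langle b,q_2\rangle=0$ holds pointwise.
\end{lemma}

\begin{proof}
Put $X=\sum_j\langle c_j,[b_0,b_j]\rangle$ and $Y=\sum\epsilon_{jkl}\langle c_j,[b_k,b_l]\rangle$. Invariance of the inner product gives
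\begin{gather*}
\langle c,q_1\rangle=2X-Y,\qquad \langle b,\re Q(c,b)\rangle=-X,\\
\langle b,\im Q(c,b)\rangle=-X-Y.
\end{gather*}
The lemma follows.
\end{proof}

\section{Outline of the argument}\label{outline}

To each monopole we attach a finite set $P\subset\mZ^3$ of bounded cardinality, near which its energy is concentrated. Let $r_1,r_2,\dots$ be the edge lengths of a minimal spanning tree of $P$, and put
\begin{equation}\label{weight}
w(P)=\prod_l r_l^{-7/2}.
\end{equation}

Cutting an edge of length $r$ divides the monopole into two parts. Moving one part relative to the other gives four tangent directions along which the curvature is $O(r^{-2}\log r)$. It follows that the Euler density is $O(w(P))$.

On the other hand, the monopoles with a given set $P$ fill a region of bounded volume. Each edge ranges over $\mZ^3$, and $7/2>3$, so the weight $w$ is integrable.

Finally, we exhaust $M^0$ by compact domains of size $L$ whose boundaries have second fundamental form $O(L^{-1}\log L)$. The boundary term of the Gauss--Bonnet--Chern formula, integrated against $dL/L$, is bounded by the integral of the same weight. It therefore tends to zero along a sequence. The Euler characteristic is then found by counting the fixed points of a torus.

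\section{Uniform estimates for monopoles}\label{uniform}

\subsection{The core}

Fix a compact invariant neighbourhood $\cU\subset\fg$ of the orbit of $\mu$, consisting of regular elements. An element of $\cU$ is conjugate to a unique element $\mu+f$ of the positive chamber. Extend the orthonormal coordinates $f_i$ of $f$ to smooth invariant functions on $\fg$.

For a monopole we abbreviate $f_i(\Phi)$ to $f_i$, and write $\sigma_i$ for the gradient of $f_i$ at $\Phi$. Then
\begin{equation}\label{sigma}
[\Phi,\sigma_i]=0,\quad \partial f_i=\langle\sigma_i,t\rangle,\quad |\nabla\sigma_i|\lesssim|t|,\quad |\Delta_0f_i|\lesssim e.
\end{equation}
Here the pairing with $\sigma_i$ is taken in $\fg$ and has values in $\mH$. Where $\Phi\in\cU$, the $\sigma_i$ form an orthonormal basis of the centralizer of $\Phi$. There the component $a^\perp=a-\sum\sigma_i\langle\sigma_i,a\rangle$ satisfies $|a^\perp|\lesssim|\nabla_0a|$.

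\begin{definition}
The \emph{core} of a monopole is the set
\[
P=\Big\{p\in\mZ^3:\int_{B(p,R_0)}e\ge\delta\Big\}.
\]
We put $\rho(x)=1+\dist(x,P)$.
\end{definition}

The small constant $\delta$ and the large constant $R_0$ are fixed in the next proof. Since the energy is fixed, the cardinality of $P$ is bounded.

\begin{lemma}\label{core}
For suitable $\delta$ and $R_0$, the core is non-empty, $\Phi\in\cU$ wherever $\rho\ge2$, and $|t|\lesssim\rho^{-1}$. Each covariant derivative of $t$ is uniformly bounded.
\end{lemma}

\begin{proof}
For a zero mode $a$, Kato's inequality reads
\begin{equation}\label{kato}
|a|\,\Delta_0|a|\le\langle a,\Delta a\rangle-|\nabla_0a|^2.
\end{equation}
By \eqref{weitz}, this gives $\Delta_0|a|\lesssim|t||a|$. The potential $|t|$ is bounded in $L^2$, so the local maximum estimate in dimension three yields
\begin{equation}\label{local}
|a(x)|\lesssim\|a\|_{L^2(B(x,1/4))}.
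\end{equation}
In particular $t$ is bounded. Elliptic regularity in local Coulomb gauges then bounds its derivatives.

If $\rho(x)\ge2$, the lattice point nearest to $x$ is not in $P$, so the energy in $B(x,R_0-1)$ is less than $\delta$. Hence
\[
|t(x)|\lesssim\delta^{1/2},\qquad (\Gamma*e)(x)\lesssim\delta^{1/2}+R_0^{-1},
\]
with constants independent of $\delta$ and $R_0$. Each invariant polynomial $I$ satisfies $|\Delta_0I(\Phi)|\lesssim e$, and therefore $|I(\Phi)-I(\mu)|\lesssim\Gamma*e$. Finitely many invariant polynomials separate the orbits. So $\Phi(x)\in\cU$ if $\delta$ and $R_0^{-1}$ are small. If $P$ were empty, $\Phi$ would reduce the structure group to $T$ over all of $\mR^3$, and $\gamma$ would vanish.

The form $\langle x,[y,z]\rangle$ vanishes when two arguments commute. Where $\Phi\in\cU$ we therefore have
\begin{equation}\label{absorb}
|\langle a,\Delta a\rangle|\le C|t||a||a^\perp|\le\tfrac12|\nabla_0a|^2+C'e|a|^2.
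\end{equation}
Thus $\Delta_0|t|\le C'|t|^3$ on $\{\rho\ge2\}$. The integral of $|t|^3$ over this set is $O(\delta^{1/2})$.

We finish with the usual point selection argument. Let $\rho(x)\ge4$ and $s=\rho(x)/2$. Let $y$ maximize $(s-|y-x|)|t(y)|$ on $B(x,s)$. Suppose that the maximum is at least $2$. On the unit ball, the function
\[
u(z)=\big|t\big(y+z/|t(y)|\big)\big|\,/\,|t(y)|
\]
then satisfies $u\le2$, $u(0)=1$ and $\Delta_0u\le4C'u$. Its $L^3$ norm is thus bounded below. The rescaling preserves this norm, so we have a contradiction when $\delta$ is small. Hence $|t(x)|\le2/s$.
\end{proof}

\subsection{Decay of zero modes}

Put $B_x=B(x,\rho(x)/4)$. We write $q=O_2(\rho^{-p})$ if, for every $x$, the root mean square of $q$ over $B_x$ is $O(\rho(x)^{-p})$. If $q=O_2(\rho^{-4})$, then $\|q\|_1\lesssim1$. Splitting integrals into $B_x$ and its complement gives
\begin{equation}\label{convolution}
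\Gamma*|q|\lesssim\rho^{-1},\qquad |x|^{-2}*\rho^{-4}\lesssim\rho^{-2}.
\end{equation}

\begin{lemma}\label{decay}
\begin{enumerate}
\item A zero mode $a$ of norm one satisfies $a=O(\rho^{-2})$ and $\nabla a=O_2(\rho^{-3})$. The same bounds hold for $t$.
\item If $q=O_2(\rho^{-4})$, then $u=\Delta^{-1}q$ satisfies $u=O(\rho^{-1})$ and $\nabla u=O_2(\rho^{-2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{core} and \eqref{absorb}, the inequality
\[
|\langle a,\Delta a\rangle|\le\tfrac12|\nabla_0a|^2+C\rho^{-2}|a|^2
\]
holds everywhere. With \eqref{kato} it gives $\Delta_0|a|\lesssim\rho^{-2}|a|$. So $|a(x)|$ is bounded by a constant times its root mean square over $B_x$. In particular, $a$ and $t$ are $O(\rho^{-3/2})$.

For a cutoff function $\chi$ we have
\begin{equation}\label{cacc}
\int|\nabla(\chi a)|^2=\int|d\chi|^2|a|^2+\int\chi^2\langle a,\Delta a\rangle.
\end{equation}
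Take $\chi=1$ on $B_x$, with support in $2B_x$. We see that $a=O(\rho^{-p})$ implies $\nabla a=O_2(\rho^{-p-1})$. Thus $\nabla_0a=O_2(\rho^{-5/2})$.

The functions $s_i=\langle\sigma_i,a\rangle$ lie in $L^2$, and $|D_0s_i|\lesssim|t||a|$ by \eqref{sigma}. The fundamental solution of $D_0$ gives
\[
|s_i(x)|\lesssim\int\frac{|t(y)||a(y)|}{|x-y|^2}\,dy\lesssim\rho(x)^{-2}.
\]
Here we used $|t||a|\lesssim\rho^{-3}$ on $B_x$, and $\int|t||a|\lesssim1$ outside it. Where $\rho\ge2$ we have $|a|\lesssim\sum|s_i|+|\nabla_0a|$. Hence $a=O_2(\rho^{-2})$, and part (1) follows.

In part (2), the bound for $u$ follows from \eqref{green} and \eqref{convolution}. The bound for $\nabla u$ follows from \eqref{cacc} applied to $u$.
\end{proof}

By \eqref{R} and Lemma \ref{decay}, the curvature of $M$ is bounded.

\section{The curvature of the moduli space}\label{curv}

\subsection{Almost flat directions}

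Let $P=S\sqcup S'$ be a partition of the core with $r=\dist(S,S')\ge8$. Choose a smooth function $\beta$ with values in $[0,1]$ and with $|d\beta|\lesssim r^{-1}$. We require that $\beta=1$ within distance $r/4$ of $S$, and $\beta=0$ beyond distance $r/2$. The support of $d\beta$ has volume $O(r^3)$, and $\rho$ is comparable to $r$ on it.

\begin{lemma}\label{flat}
There is a zero mode $v$ such that
\[
\|v-\beta t\|_2\lesssim r^{-1/2},\qquad |R(v,\cdot,\cdot,\cdot)|\lesssim r^{-2}\log r.
\]
\end{lemma}

\begin{proof}
We first correct the abelian tail of $\beta t$. Put
\[
\eta_i=\partial\big(\Gamma*(\beta\Delta_0f_i)\big)-\beta\,\partial f_i,\qquad
\psi=\beta t+\sum_i\sigma_i\eta_i,\qquad v=\Pi\psi.
\]
Since $f_i$ vanishes at infinity, $f_i=\Gamma*\Delta_0f_i$. Therefore
\[
|\eta_i(x)|\lesssim\int\frac{|\beta(y)-\beta(x)|}{|x-y|^2}\,\rho(y)^{-4}\,dy.
\]
The region $|x-y|\ge r/8$ contributes $O(r^{-2})$. In the remaining region, the integrand vanishes unless $\rho(y)\ge r/8$, so the contribution is $O(r^{-3})$. Together with \eqref{convolution}, this gives
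\[
|\eta_i|\lesssim\kappa:=\min(r^{-2},\rho^{-2}).
\]
We have $D(\beta t)=(D_0\beta)t$ and $D_0\eta_i=-(D_0\beta)\partial f_i$. By \eqref{sigma},
\[
D\psi=(D_0\beta)\,t^\perp+O(\rho^{-2}\kappa).
\]
On the support of $d\beta$ we have $|t^\perp|\lesssim|\nabla_0t|=O_2(\rho^{-3})$. Also $\int\rho^{-3}\kappa\lesssim r^{-2}\log r$. It follows that
\begin{equation}\label{error}
\int\rho^{-1}|D\psi|\lesssim r^{-2}\log r,\qquad \|D\psi\|_{6/5}\lesssim r^{-3/2}.
\end{equation}
Since $\|\kappa\|_2\lesssim r^{-1/2}$, the first assertion follows from \eqref{green}.

Now fix zero modes $b$ and $c$ of norm one. Put $u_1=\Delta^{-1}q_1$ and $u_2=\Delta^{-1}q_2$. The right side of \eqref{R} has the form $(v,\Xi)$, where $\Xi$ is a sum of pointwise brackets of $c$ with $u_1$ and of $b$ with $u_2$. Lemma \ref{decay} gives
\[
\Xi=O(\rho^{-3}),\qquad D\Xi=O_2(\rho^{-4}),\qquad \Delta^{-1}D\Xi=O(\rho^{-1}).
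\]
In the decomposition
\[
(v,\Xi)=(\beta t,\Xi)+\sum_i(\sigma_i\eta_i,\Xi)-(D\psi,\Delta^{-1}D\Xi),
\]
the last two terms are therefore $O(r^{-2}\log r)$, by \eqref{error} and the bound on $\eta_i$.

For the first term, \eqref{weitz} gives $Q(t,b)=-\frac12\Delta b$, and likewise for $c$. Integrating by parts, we find
\begin{align*}
-2(\beta t,\Xi)&=\int\beta\big(\langle\Delta c,u_1\rangle+\langle\Delta b,u_2\rangle\big)\\
&=\int\beta\big(\langle c,q_1\rangle+\langle b,q_2\rangle\big)+\int|d\beta|\;O_2(\rho^{-4}).
\end{align*}
The first integral in the last line vanishes by Lemma \ref{algebra}. The second is $O(r^{-1}r^{-4}r^3)=O(r^{-2})$.
\end{proof}

\subsection{Adapted frames}

Recall the weight $w(P)$ from \eqref{weight}.

\begin{lemma}\label{frame}
At a monopole with core $P$, the space $(t\mH)^\perp$ has an orthonormal basis $(\xi_a)$ and numbers $1\le\ell_a\le1+\diam P$ such that
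\[
|R(\xi_a,\cdot,\cdot,\cdot)|\lesssim\ell_a^{-7/4},\qquad \prod_a\ell_a^{-7/8}\lesssim w(P).
\]
The basis consists of quadruples $\xi,\xi i_1,\xi i_2,\xi i_3$, on each of which $\ell_a$ is constant.
\end{lemma}

\begin{proof}
Let $r_1\ge\dots\ge r_s$ be those edge lengths of a minimal spanning tree of $P$ which exceed a large constant $r_*\ge4R_0$. Deleting the $l$-th edge divides $P$ into two sets, and by minimality their distance is $r_l$. Let $\beta_l$ and $v_l$ be as in Lemma \ref{flat}. Put $\beta_0=1$ and $v_0=t$.

Let $z_0,\dots,z_s\in\mH$. The function $\sum\beta_lz_l$ is constant on each ball $B(p,R_0)$ with $p\in P$. Its values at the two ends of the $l$-th edge differ by $\pm z_l$. Each of these balls carries energy at least $\delta$, so
\[
\Big\|\sum\beta_ltz_l\Big\|_2\gtrsim\max_l|z_l|.
\]
For $r_*$ large, Lemma \ref{flat} gives the same lower bound for $\|\sum v_lz_l\|_2$.

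Apply the quaternionic Gram--Schmidt process to $v_0,v_1,\dots,v_s$, in this order. By the lower bound, its coefficients are bounded. We have $R(t,\cdot)=0$, and $R(az,bz)=R(a,b)$ for unit quaternions $z$. Hence the curvature along the $l$-th new quaternionic line is $O(r_l^{-7/4})$ for $l\ge1$. Give its four basis vectors the number $\ell_a=r_l$. Complete the basis by quadruples with $\ell_a=1$. The edges of length at most $r_*$ change $w(P)$ only by a bounded factor.
\end{proof}

\begin{corollary}\label{product}
Consider a form of top degree on $(t\mH)^\perp$ which is a wedge product of curvature forms $R(\cdot,\cdot,b,c)$, with $|b|,|c|\le1$, and of one-forms of norm $O((1+\diam P)^{-7/8})$. Then its norm is $O(w(P))$.
\end{corollary}

\begin{proof}
On $(\xi_a,\xi_{a'})$, a curvature form is
\[
O\big(\min(\ell_a^{-7/4},\ell_{a'}^{-7/4})\big)=O\big(\ell_a^{-7/8}\ell_{a'}^{-7/8}\big).
\]
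On $\xi_a$, each of the one-forms is $O(\ell_a^{-7/8})$. Every basis vector occurs exactly once in each term of the wedge product.
\end{proof}

\section{The moduli space at infinity}\label{infinity}

\subsection{Monopoles with a given core}

\begin{lemma}\label{path}
Let $\mA$ and $\mA+a$ be monopoles in $\cC$, with $\mA$ smooth. If $\varepsilon=\|a\|_2+\|a\|_4$ is less than a fixed constant, then their distance in $M$ is $O(\varepsilon)$.
\end{lemma}

\begin{proof}
By \eqref{weitz}, \eqref{green} and the bound on $t$, the operator $D^*\Delta^{-1}$ maps $L^1\cap L^2$ to $H^1\subset L^2\cap L^4$, with uniformly bounded norm. For $0\le\tau\le1$, the contraction principle gives a unique small solution of
\[
b_\tau=\tfrac12D^*\Delta^{-1}\big(Q(\tau a+b_\tau,\tau a+b_\tau)-\tau Q(a,a)\big).
\]
It depends smoothly on $\tau$, with derivative $O(\varepsilon^2)$ in $H^1$, and $b_0=b_1=0$. Since $\im Da=\frac12Q(a,a)$, each $\mA+\tau a+b_\tau$ is a monopole. This path has length $O(\varepsilon)$.
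\end{proof}

Let $M_P\subset M$ be the set of monopoles with core $P$.

\begin{lemma}\label{cell}
The set $M_P$ is relatively compact. It is covered by a number of unit balls which is bounded independently of $P$.
\end{lemma}

\begin{proof}
By merging balls finitely many times, we cover $\{\rho\le2\}$ by boundedly many balls $B_c$ of bounded radii, with centres $x_c$, such that the balls $4B_c$ are disjoint. The choice depends only on $P$.

Take a monopole in $M_P$. Outside the balls, $\Phi$ reduces the structure group to $T$. In this reduction $\Phi=\mu+f$ and $A=A^T+\zeta$, where $A^T$ is a $T$-connection and $\zeta$ takes values in $\ft^\perp$. From $\nabla\Phi=df+[\zeta,\Phi]$ we get $\zeta=O(\rho^{-2})$. The $\ft$-component of the monopole equation becomes
\[
F_{A^T}=-*df+O(\rho^{-4}).
\]
Let $-2\pi\gamma_c$ be the flux of $F_{A^T}$ through $\partial B_c$. The $\gamma_c$ are bounded elements of the coroot lattice, with sum $\gamma$. There are boundedly many possibilities, so we may regard them as fixed. Put
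\[
f_*=-\sum_c\frac{\gamma_c}{2|x-x_c|}.
\]
Choose a smooth pair $\mA_*\in\cC$ which equals the Dirac solution with Higgs field $\mu+f_*$ on $Y=\mR^3\setminus\bigcup2B_c$, and which has uniformly bounded derivatives on each $4B_c$.

We claim that the monopole has a representative $\mA_*+a$ with
\begin{equation}\label{rep}
|a|\lesssim\rho^{-2},\qquad \|\nabla a\|_\infty+\|\nabla a\|_2\lesssim1.
\end{equation}

The closed form $F_{A^T}+*df_*$ has no periods. By cutting off a primitive on each annulus $3B_c\setminus B_c$, we extend it from $Y$ to a closed form $\omega$ on $\mR^3$ with bounded derivatives. Similarly, we extend $f-f_*$ from $Y$ to a function $\tilde f$ on $\mR^3$. The vector field $E=*\omega+d\tilde f$ is $O(\rho^{-4})$ and has bounded derivatives. Since $*\omega$ is divergence free and $\tilde f$ vanishes at infinity,
\[
\tilde f=-\operatorname{div}(\Gamma*E),\qquad \omega=db\quad\text{with}\quad b=\operatorname{curl}(\Gamma*E).
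\]
By \eqref{convolution} and the standard estimates for $\Gamma$, both $\tilde f$ and $b$ satisfy the bounds \eqref{rep}. So does $\zeta$, by Lemmas \ref{core} and \ref{decay}.

On the simply connected set $Y$, the connection $A^T$ has the same curvature as the Dirac connection plus $b$. So the two are isomorphic. This gives an isomorphism of $G$-bundles over $Y$ under which $\mA-\mA_*$ has components $\tilde f$ and $b+\zeta$.

In radial gauges on $4B_c$, this isomorphism is a map from $4B_c\setminus2B_c$ to $G$ with bounded derivatives. Such maps form a relatively compact family, and $\pi_2(G)=0$. They therefore extend over $2B_c$ with bounded $C^2$ norm. We are free to compose the isomorphism over $Y$ with any constant in $T$, so every framing is obtained. This proves the claim.

A field satisfying \eqref{rep} has norm $O(s^{-1/2})$ in $L^2\cap L^4$ on $\{\rho\ge s\}$. The set $\{\rho\le s\}$ lies in boundedly many balls of radius $s$, on which the Arzel\`a--Ascoli theorem applies. So for each $\varepsilon>0$, these fields can be divided into classes of diameter at most $\varepsilon$ in $L^2\cap L^4$, and the number of classes is bounded independently of $P$. Lemma \ref{path} now gives the covering.

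Likewise, every sequence of such representatives has a subsequence converging in $L^2\cap L^4$ and weakly in $H^1$. The limit is a monopole in $\cC$, and the subsequence converges to it in $M$ by Lemma \ref{path}.
\end{proof}

\subsection{An exhaustion}

Fix a smooth radial function $g$, non-decreasing in $|x|$, which equals $|x|^2$ for $|x|\le1$ and is constant for $|x|\ge2$. Put $g_L(x)=g(x/L)$, and define a smooth function on $N$ by
\[
K_L=\iint g_L(x-y)\,e(x)\,e(y)\,dx\,dy.
\]
It is invariant under $T$ and under rotations. With $c_0=\delta^2/16$, put
\[
\Omega_L=\{K_L\le c_0\},\qquad \Sigma_L=\{K_L=c_0\}.
\]

\begin{lemma}\label{exhaust}
There is a constant $L_0$ such that the following hold for $L\ge L_0$.
\begin{enumerate}
\item On $\Omega_L$ we have $\diam P\le L/2$, and $\Omega_L$ is compact.
\item $\Sigma_L$ is a smooth hypersurface whose second fundamental form is $O(L^{-1}\log L)$.
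\item The $\Omega_L$ increase and exhaust $N$. Outside $\Omega_{L_0}$, the $\Sigma_L$ are the level sets $\{\lambda=L\}$ of a smooth function with $0<|d\lambda|\lesssim1$.
\end{enumerate}
In particular, $N$ is complete.
\end{lemma}

\begin{proof}
Suppose that two points of $P$ are more than $L/2$ apart, with $L\ge8R_0$. The balls of radius $R_0$ around them then contribute at least $2\delta^2/16>c_0$ to $K_L$. This proves the bound on the diameter. Up to lattice translations, only finitely many cores satisfy this bound. So $\Omega_L$ is compact by Lemma \ref{cell}.

Next we differentiate the energy density. Write $F_{\kappa\nu}=[\nabla_\kappa,\nabla_\nu]$. Then $e=\frac14\sum|F_{\kappa\nu}|^2$, $\sum_\kappa\nabla_\kappa F_{\kappa\nu}=0$ and $\sum_\nu F_{j\nu}i_\nu=-ti_j$. Along a path of monopoles with velocity $a$, this gives
\begin{equation}\label{edot}
\dot e=-\sum_j\partial_j\langle ti_j,a\rangle.
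\end{equation}
For a fixed function $h$, the functional $H=\int he$ therefore has differential $dH(a)=(t\,\partial h,a)$.

In the chart of Section \ref{prelim}, the ray through a unit zero mode $a$ is
\[
\mA+\tau a+\tfrac12\tau^2D^*u+O(\tau^3),\qquad u=\Delta^{-1}Q(a,a).
\]
The metric has no first order term in this chart, since $D^*u$ is orthogonal to the zero modes. Thus
\[
\operatorname{Hess}H(a,a)=(t\,\partial h,D^*u)+\sum_{j,\nu}\int\partial_jh\,\langle\nabla_ja_\nu-\nabla_\nu a_j,a_\nu\rangle.
\]
Integrate by parts, using $Dt=0$ and $\sum\nabla_\nu a_\nu=0$. All derivatives then fall on $h$, and Lemma \ref{decay} gives
\begin{equation}\label{hess}
|\operatorname{Hess}H(a,a)|\lesssim\int|\nabla^2h|\big(|t||u|+|a|^2\big)\lesssim\int|\nabla^2h|\,\rho^{-3}.
\end{equation}

At a given monopole, take $h=g_L*e$ and keep this function fixed. For $m=1,2$ we have $|\nabla^mh|\lesssim L^{-m}$ everywhere, and $|\nabla^mh|\lesssim L^{3-m}\rho^{-4}$ where $\rho\ge8L$. This decay justifies the integrations by parts above. Moreover,
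\[
\nabla K_L=2\,\Pi(t\,\partial h),
\]
\[
\operatorname{Hess}K_L=2\operatorname{Hess}H+2\iint g_L(x-y)\,\dot e(x)\,\dot e(y)\,dx\,dy.
\]
By \eqref{edot}, the last integral is $O(L^{-2})$. With \eqref{hess} we obtain
\begin{equation}\label{upper}
|\nabla K_L|\lesssim L^{-1},\qquad |\operatorname{Hess}K_L|\lesssim L^{-2}\log L.
\end{equation}

Now let the monopole lie on $\Sigma_L$, and choose $p\in P$. All but $O(1/L)$ of the energy lies within distance $L/4$ of $P$, in a set of diameter at most $L$. Therefore
\[
-L\,\partial_LK_L=2\int(x-p)\cdot\nabla h\;e\,dx=2c_0+O(L^{-1}).
\]
In the middle integral, the region $|x-p|\ge10L$ contributes $O(1/L)$. The Cauchy--Schwarz inequality on the remaining region gives $\|t\,\partial h\|_2\gtrsim L^{-1}$. On the other hand,
\[
\|(1-\Pi)(t\,\partial h)\|_2\lesssim\big\||t|\,|\nabla^2h|\big\|_{6/5}\lesssim L^{-3/2}.
\]
So $|\nabla K_L|\gtrsim L^{-1}$ on $\Sigma_L$ for large $L$. Together with \eqref{upper}, this proves (2).

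For a fixed monopole, $K_L\to0$ as $L\to\infty$. Whenever $K_L=c_0$ and $L\ge L_0$, we have $\partial_LK_L\le-c_0/L$. So a point outside $\Omega_{L_0}$ lies on exactly one $\Sigma_L$ with $L>L_0$, and the implicit function theorem gives (3). Extended by the constant $L_0$ on $\Omega_{L_0}$, the function $\lambda$ is proper and Lipschitz. Hence $N$ is complete.
\end{proof}

\subsection{Integrability}

Let $N_P$ be the image of $M_P$ in $N$. The sets $N_P$ with $0\in P$ cover $N$. Define
\[
W(m)=\inf\{w(P):0\in P,\ m\in N_P\}.
\]

\begin{lemma}\label{integrable}
The function $W$ is integrable over $M^0$.
\end{lemma}

\begin{proof}
The manifold $N$ is complete and Ricci flat. By Bishop's inequality its unit balls have bounded volume, so $\operatorname{vol}N_P\lesssim1$ by Lemma \ref{cell}. A set $P$ containing $0$ is determined by a rooted spanning tree and the vectors of its edges. The number of vertices is bounded. Therefore
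\[
\int_NW\lesssim\sum_{P\ni0}w(P)\le\sum_{\text{trees}}\ \prod_{\text{edges}}\ \sum_{z\in\mZ^3\setminus\{0\}}|z|^{-7/2}<\infty.
\]
Since $W$ is invariant under the phase flow, its integral over $N$ is a positive constant times its integral over $M^0$.
\end{proof}

\begin{corollary}\label{conv}
Every Chern--Weil form of top degree and every Rozansky--Witten integrand is absolutely integrable over $M^0$.
\end{corollary}

\begin{proof}
A Chern--Weil form of top degree is $O(W)$ by Corollary \ref{product}. Let $\dim M^0=4n$. A Rozansky--Witten integrand is obtained by contracting $2n$ copies of the curvature with parallel tensors, where each copy retains one antiholomorphic form index. In the frame of Lemma \ref{frame}, each quaternionic line supplies two of these $2n$ indices. So the line contributes a factor $O(\ell_a^{-7/2})$, and the integrand is again $O(W)$.
\end{proof}

\section{The Gauss--Bonnet--Chern integral}\label{integral}

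Put $\Omega_L^0=\Omega_L\cap M^0$ and $\Sigma_L^0=\Sigma_L\cap M^0$. The function $\lambda$ is invariant under the phase flow, so its gradient is tangent to $M^0$. By Lemma \ref{exhaust}, $M^0$ deformation retracts onto the compact manifold with boundary $\Omega_L^0$, for every $L>L_0$. In particular, its Euler characteristic is defined.

\begin{lemma}\label{euler}
If $\gamma=k\alpha^\vee$ for a positive root $\alpha$, then $\chi(M^0)=k|\alpha^\vee|^2/2$. Otherwise $\chi(M^0)=0$.
\end{lemma}

\begin{proof}
We argue on each component of $N$. Let $\mT$ be the product of $T$ with the circle of rotations about the third axis. It preserves $d\varphi$, so it shifts $\varphi$ by a character. This character is non-trivial on $T$. The identity component $\mT'$ of its kernel acts on $\Omega_L^0$. The Euler characteristic of a compact manifold with boundary equals that of the fixed set of a torus action. So it suffices to find the fixed points of $\mT'$.

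The identity component $S$ of $\mT'\cap T$ has codimension one in $T$. Suppose that a point of $N$ is fixed by $\mT'$. Since $T$ preserves the energy density and non-zero translations do not, $S$ fixes each lift of this point to $M$. Thus $S$ extends to a group of automorphisms of the monopole, and the monopole reduces to the centralizer of $S$.

The Lie algebra of this centralizer is either $\ft$, or $\ker\alpha\oplus\mathfrak{su}(2)_\alpha$ for a positive root $\alpha$. An abelian monopole on $\mR^3$ is trivial, because its Higgs field is bounded and harmonic. Since $\gamma\ne0$, the second case holds. The monopole is then an $SU(2)$ monopole of some charge $k\ge1$, embedded along $\alpha$, and $\gamma=k\alpha^\vee$. For all other charges there are no fixed points.

The torus $\mT'$ maps onto the rotation circle. So this $SU(2)$ monopole is invariant under the rotations, up to translations and changes of framing. Donaldson's theorem \cite{Do} identifies framed $SU(2)$ monopoles of charge $k$ with rational maps of degree $k$ vanishing at infinity. Rotations about the third axis and translations act by rotating and translating the variable, and by multiplying the map by constants. A change of framing multiplies the map by a phase; see \cite{HMM}. The invariant maps are therefore $c/(z-z_0)^k$. They form a single circle $C\subset N$.

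Conversely, let $\gamma=k\alpha^\vee$. The circle $C$ is invariant under $\mT$, and the phase flow goes around it once in time $2\pi/\alpha(\mu)$. Along this flow, $\varphi$ changes at the rate $\|t\|_2^2/2\pi=\langle\mu,\gamma\rangle$. So $\varphi|_C$ is a covering of degree
\begin{equation}\label{degree}
\frac{\langle\mu,\gamma\rangle}{\alpha(\mu)}=\frac{k|\alpha^\vee|^2}{2}.
\end{equation}
The finite set $C\cap M^0$ is invariant under the connected group $\mT'$, and hence is fixed pointwise. It is the whole fixed set, and its cardinality is \eqref{degree}.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $G$ be a compact, simple, simply connected group. Let $\mu$ be a regular mass and $\gamma$ a non-zero charge. The Euler form of the centred monopole moduli space $M^0$ is absolutely integrable, and
\[
\int_{M^0}\Eul=\chi(M^0).
\]
This number is $k|\alpha^\vee|^2/2$ if $\gamma=k\alpha^\vee$ for a positive root $\alpha$, and it is zero otherwise.
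\end{theorem}

\begin{proof}
Absolute integrability is part of Corollary \ref{conv}. For $L>L_0$, Chern's formula \cite{Ch} states that
\begin{equation}\label{chern}
\chi(M^0)=\chi(\Omega_L^0)=\int_{\Omega_L^0}\Eul+\int_{\Sigma_L^0}\Theta.
\end{equation}
Here $\Theta$ is a universal linear combination of wedge products of the curvature forms of $M^0$ and of the one-forms $\langle\nabla\nu,b\rangle$. The vector $\nu$ is the unit normal, and $b$ runs through an orthonormal frame.

Since $M^0$ is totally geodesic in $N$, Lemma \ref{exhaust} shows that these one-forms are $O(L^{-1}\log L)$. We extend them by zero in the normal direction. They and the one-form $\nu^\flat/L$ are $O((1+\diam P)^{-7/8})$, because $\diam P\le L/2$. Corollary \ref{product}, applied to $(\nu^\flat/L)\wedge\Theta$, gives
\[
L^{-1}\,\big|\Theta|_{\Sigma_L^0}\big|\lesssim W.
\]
By the coarea formula and Lemma \ref{integrable},
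\[
\int_{L_0}^\infty\frac{dL}{L}\int_{\Sigma_L^0}|\Theta|\lesssim\int_{M^0\setminus\Omega_{L_0}^0}W\,|d\lambda|<\infty.
\]
The integral of $dL/L$ diverges. So the boundary term in \eqref{chern} tends to zero along some sequence $L\to\infty$. Dominated convergence gives $\int_{M^0}\Eul=\chi(M^0)$, and Lemma \ref{euler} gives the value.
\end{proof}

\begin{example}
For $G=SU(2)$ and charge $k$, one has $N=(S^1\times\widetilde M_k)/\mZ_k$, where $\widetilde M_k$ is the simply connected centred space. By \eqref{degree}, $\varphi$ has degree $k$ along the phase circle. Hence $M^0=\widetilde M_k$, and the integral equals $k$, as conjectured in \cite{DKM}.
\end{example}

\begin{example}
For $G=SU(3)$ and $\gamma=n_1\alpha_1^\vee+n_2\alpha_2^\vee$, the integral equals $k$ when $(n_1,n_2)$ is $(k,0)$, $(0,k)$ or $(k,k)$. It vanishes in all other cases. For $(1,1)$, the centred space is the Taub--NUT manifold \cite{LWY}, and we recover its known total curvature $1$. For $G=G_2$ and $\gamma=k\alpha^\vee$, the integral is $k$ if $\alpha$ is long and $3k$ if $\alpha$ is short.
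\end{example}

\section{Conclusion}

We have evaluated the Gauss--Bonnet--Chern integral of every centred monopole moduli space with maximal symmetry breaking. By Theorem \ref{main}, no clustering region contributes a boundary term, and the value \eqref{result} depends only on the position of the charge in the coroot lattice. The proof also shows that these spaces have bounded curvature and finite topological type, and that their Chern--Weil and Rozansky--Witten integrals converge absolutely. We have not addressed whether the latter satisfy the IHX relation. The regularity of the mass is used in Lemma \ref{core}, and the case of a non-abelian unbroken group is not covered.

\begin{thebibliography}{99}

\bibitem{AH} M. F. Atiyah and N. J. Hitchin, \emph{The Geometry and Dynamics of Magnetic Monopoles}, Princeton University Press, 1988.

\bibitem{Bi1} R. Bielawski, Monopoles and the Gibbons--Manton metric, Comm. Math. Phys. 194 (1998), 297--321.

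\bibitem{Bi2} R. Bielawski, Monopoles and clusters, Comm. Math. Phys. 284 (2008), 675--712.

\bibitem{CG} J. Cheeger and M. Gromov, On the characteristic numbers of complete manifolds of bounded curvature and finite volume, in \emph{Differential Geometry and Complex Analysis}, Springer, 1985, 115--154.

\bibitem{Ch} S.-S. Chern, On the curvatura integra in a Riemannian manifold, Ann. of Math. 46 (1945), 674--684.

\bibitem{Do} S. K. Donaldson, Nahm's equations and the classification of monopoles, Comm. Math. Phys. 96 (1984), 387--407.

\bibitem{DHK} N. Dorey, T. J. Hollowood and V. V. Khoze, Notes on soliton bound-state problems in gauge theory and string theory, arXiv:hep-th/0105090.

\bibitem{DKM} N. Dorey, V. V. Khoze and M. P. Mattis, Multi-instantons, three-dimensional gauge theory, and the Gauss--Bonnet--Chern theorem, Nucl. Phys. B 502 (1997), 94--106; arXiv:hep-th/9704197.

\bibitem{FKS} K. Fritzsch, C. Kottke and M. Singer, Monopoles and the Sen conjecture: Part I, arXiv:1811.00601.

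\bibitem{GP} D. Groisser and T. H. Parker, The Riemannian geometry of the Yang--Mills moduli space, Comm. Math. Phys. 112 (1987), 663--689.

\bibitem{HT} N. Habegger and G. Thompson, The universal perturbative quantum 3-manifold invariant, Rozansky--Witten invariants, and the generalized Casson invariant, arXiv:math/9911049.

\bibitem{HMM} N. J. Hitchin, N. S. Manton and M. K. Murray, Symmetric monopoles, Nonlinearity 8 (1995), 661--692.

\bibitem{JT} A. Jaffe and C. H. Taubes, \emph{Vortices and Monopoles}, Birkh\"auser, 1980.

\bibitem{KS} C. Kottke and M. Singer, Partial compactification of monopoles and metric asymptotics, Mem. Amer. Math. Soc. 280 (2022).

\bibitem{LWY} K. Lee, E. J. Weinberg and P. Yi, The moduli space of many BPS monopoles for arbitrary gauge groups, Phys. Rev. D 54 (1996), 1633--1643.

\bibitem{Me} J. Mendizabal, A hyper-K\"ahler metric on the moduli spaces of monopoles with arbitrary symmetry breaking, Ann. Global Anal. Geom. 66 (2024).

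\bibitem{RS} J. Roberts and J. Sawon, Generalisations of Rozansky--Witten invariants, arXiv:math/0112210.

\bibitem{RW} L. Rozansky and E. Witten, Hyper-K\"ahler geometry and invariants of three-manifolds, Selecta Math. 3 (1997), 401--458.

\bibitem{SS} G. Segal and A. Selby, The cohomology of the space of magnetic monopoles, Comm. Math. Phys. 177 (1996), 775--787.

\bibitem{T1} C. H. Taubes, Stability in Yang--Mills theories, Comm. Math. Phys. 91 (1983), 235--263.

\bibitem{T2} C. H. Taubes, Min-max theory for the Yang--Mills--Higgs equations, Comm. Math. Phys. 97 (1985), 473--540.

\end{thebibliography}

\end{document}
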